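\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}

\title{Exact periodic stripes for colloidal particles\\ with sticky attraction and Yukawa repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

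\begin{document}
\maketitle

\begin{abstract}
We study hard disks in the plane which attract each other at contact and repel each other through the Yukawa (screened Coulomb) potential. The disks move freely and the pair potential is radial. At half of the close packing density, and for an open set of parameters with long screening length, we prove that the ground state is unique up to isometries. It is a periodic array of parallel strips, each made of the same number of close-packed rows. The result is uniform in the volume. For every supercritical coupling and long screening length, we also show that low energy configurations consist of perfect strips outside a set of small density.
\end{abstract}

\section{Introduction}

Charged colloidal particles which stick together at short distance do not always collect into one large aggregate. The electrostatic repulsion, screened by the solvent, can stop the growth at a finite size. Experiments and simulations then show clusters or regularly spaced stripes \cite{Sear,IR,CCA}. This is a basic instance of spontaneous pattern formation, since the particles interact through a single radial potential which singles out no direction.

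Rigorous results on stripes concern two simplified descriptions. In the first one, the particles are confined to a given lattice. Periodic ground states were obtained in one dimension by Giuliani, Lebowitz and Lieb \cite{GLL}, and in higher dimension by Giuliani and Seiringer \cite{GS}.

In the second one, the particles are replaced by a set and the attraction by its perimeter. After the work of Goldman and Runa \cite{GR}, exact stripes were obtained by Daneri and Runa for anisotropic power laws \cite{DR19,DR21}, for an anisotropic Yukawa model of colloids \cite{DR20}, and for isotropic power laws \cite{DR24}. These results hold near a critical coupling. Recently Reggiani \cite{Reg} proved that stripes minimize the isotropic Yukawa functional in dimensions $2\le d\le7$, whenever the optimal width is finite and compatible with the box.

For particles which move freely, crystallization in the plane is known for sticky disks \cite{Har,HR,DF} and for some Lennard-Jones type potentials \cite{The}. There the ground state is one homogeneous crystal. To our knowledge, microphase separation into stripes has not been proved for freely moving particles with short-range attraction and long-range repulsion. The aim of this paper is to prove it. The system has to build a lattice at the scale of the particles and, at the same time, a periodic pattern at a much larger scale.

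A \emph{configuration} is a set $X\subset\R^2$ whose points have mutual distances at least $1$. The pair potential is
\begin{equation}\label{eq:V}
V(r)=-\one_{\{r=1\}}+\eps\,G_\mu(r),\qquad G_\mu(r)=\frac1{2\pi}K_0(\mu r),\qquad \eps=A\mu^3 .
\end{equation}
The first term is the sticky attraction of Heitmann and Radin. The kernel $G_\mu$ is the planar Yukawa potential, that is, the fundamental solution of $\mu^2-\Delta$. If $X$ is periodic with respect to some lattice $\Lambda$, we set $T=\R^2/\Lambda$ and
\[
\Ecal(X)=\frac12\sum_{x\in X/\Lambda}\ \sum_{y\in X\setminus\{x\}}V(|x-y|),\qquad e(X)=\frac{\Ecal(X)}{|T|}.
\]
Let $b=\sqrt3/2$, the area per particle of the close packing. We call $X$ \emph{half filled} if it has $N=|T|/(2b)$ particles per period.

A \emph{perfect strip} of $n$ rows is an isometric copy of
\[
P_n=\{(j+i/2,\,ib):\ j\in\Z,\ 0\le i<n\}.
\]
Its \emph{slab} is the corresponding copy of $\R\times(-\frac b2,nb-\frac b2)$, and its \emph{width} is $nb$. The candidate ground state is
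\[
S_n=\bigcup_{k\in\Z}\big(P_n+k\,(n/2,\,2nb)\big).
\]
Its slabs have width and distance $nb$, and the two rows facing each other across a gap are staggered by $1/2$. For odd $n$ it is not a subset of a triangular lattice.

The function
\[
F(y)=\frac{\sinh y-y}{1+\cosh y}
\]
increases from $0$ to $1$ on $(0,\infty)$, with $F'>0$. For $A>3$ we define $y_A$ by $F(y_A)=3/A$, and we set $h_*=y_A/\mu$. To leading order, $A=3$ is the critical coupling of the continuum model and $h_*$ is its optimal width. Our main result is the following.

\begin{theorem}\label{thm:main}
For every compact interval $I\subset(3,\infty)$ there exist $\mu_0,\eta>0$ with the following property. Let $A\in I$, $0<\mu\le\mu_0$ and $n\in\N$ satisfy
\begin{equation}\label{eq:window}
|n-h_*/b|\le\eta .
\end{equation}
Then $e(X)\ge e(S_n)$ for every half filled periodic configuration $X$. Equality holds if and only if $X$ is isometric to $S_n$.
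\end{theorem}

The period lattice of $X$ is arbitrary, and $\mu_0$, $\eta$ do not depend on it. For each $A$, condition \eqref{eq:window} holds for a fixed proportion of the large values of $1/\mu$. Periodic boundary conditions are not needed to select the pattern.

\begin{corollary}\label{cor:free}
Under the assumptions of Theorem \ref{thm:main}, let $X_L$ minimize the energy among the configurations of $\lfloor L^2/(2b)\rfloor$ particles in $[0,L]^2$. Fix $r,\delta>0$. For all $p\in[0,L]^2$ outside a set of area $O(L)$, there is an isometric copy $S$ of $S_n$ such that, in $B(p,r)$, every particle of either $X_L$ or $S$ is within $\delta$ of a particle of the other.
\end{corollary}

A condition like \eqref{eq:window} is necessary. When $h_*/b=n+\frac12$, it is better to alternate strips of $n$ and $n+1$ rows (Remark \ref{rmk:alt}). For arbitrary couplings we prove a weaker statement.

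\begin{theorem}\label{thm:all}
For every compact interval $I\subset(3,\infty)$ there exist $\mu_0,C>0$ with the following property. Let $A\in I$ and $0<\mu\le\mu_0$. Let $X$ be a half filled periodic configuration such that $e(X)$ exceeds the infimum over all such configurations by at most $\mu^3$. Let $r\ge1$ and $1\le\lambda\le\sqrt{h_*}/C$. Then, for all $p$ outside a set of density at most $Cr^2/\lambda^2$, $X$ coincides in $B(p,rh_*)$ with a union of perfect strips. In this ball the widths and the gaps differ from $h_*$ by at most $\lambda$, and consecutive strips form angles at most $\lambda/h_*$.
\end{theorem}

In a colloidal monolayer the repulsion is usually modelled by the three-dimensional screened Coulomb potential. This case is covered too.

\begin{theorem}\label{thm:dlvo}
Theorem \ref{thm:main} holds also for $V(r)=-\one_{\{r=1\}}+A\mu^2e^{-\mu r}/r$, with $I\subset(\frac34,\infty)$ and $y_A$ defined by
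\[
\int_0^\infty F\big(y_A\sqrt{1+\tau^2}\big)(1+\tau^2)^{-3/2}\dd\tau=\frac3{4A}.
\]
\end{theorem}

We do not treat three-dimensional packings, other densities, soft attractions or positive temperature.

Let us describe the proof. A continuum limit alone cannot give Theorem \ref{thm:main}, because any error proportional to the volume leaves room for a positive density of defects. Every error has to vanish on $S_n$ and be bounded by a cost that we control.

We first draw a family of curves around an arbitrary configuration, whose length is paid by the missing contacts. This starts from Euler's formula, as in \cite{Har,HR,DF}. We then replace the particles by the set that these curves bound. The error is concentrated at the defects, because the mean field of a row equals exactly that of a slab outside the slab.

To the set we apply the comparison kernel of Reggiani \cite{Reg}. This is the main external ingredient, and we reprove what we need of it. We use its remainder to control the corners, the widths and the tilts of the strips. The division into good and bad regions is in the spirit of \cite{GS,DR19,DR20}. Finally, we treat the exponentially small interaction which fixes the relative shift of the strips.

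\subsection{Structure of the paper}
In Section \ref{sec:prel} we split the nonlocal term and construct the curves. Section \ref{sec:1D} deals with rows and strips. In Section \ref{sec:sets} we pass from particles to sets. Section \ref{sec:rig} contains the rigidity estimate, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. The other results are proved in Section \ref{sec:other}.

\section{Setting and preliminary results}\label{sec:prel}

\subsection{Notation and preliminary definitions}
We fix $I$ and take $\mu$ small. The letter $h$ denotes a trial width with $h_*/2\le h\le2h_*$. Constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $I$. We write $G=G_\mu$, $\Lcal=\mu^2-\Delta$ and
\begin{equation}\label{eq:par}
a=\frac{\mu}{2\sinh(\mu b/2)},\qquad \gamma=\frac{\eps a^2}8,\qquad
\sigma_h=\frac{2\gamma}{\mu^3}F(\mu h)=\frac A3F(\mu h)+O(\mu^2).
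\end{equation}
Thus $\mu$ is of order $h^{-1}$, while $\eps$ and $\gamma$ are of order $h^{-3}$.

All objects are $\Lambda$-periodic. Balls are taken in the plane. Integrals, sums, lengths and scalar products $\langle\cdot,\cdot\rangle$ of periodic objects are taken over one period, unless a ball is specified. In coordinates $(s,z)$, we denote the triangular lattice and the half lattice by
\[
\TT=\{(j+i/2,ib):\ i,j\in\Z\},\qquad \TT_-=\TT\cap\{z\le0\}.
\]

\subsection{Splitting and lower bounds}
Let $\Gamma$ be a periodic, locally finite family of polygonal curves, counted with multiplicity, and let $|\Gamma|$ be its length. We say that $\Gamma$ \emph{bounds} a periodic set $E$ if almost every segment has exactly one endpoint in $E$ precisely when it crosses $\Gamma$ an odd number of times. In this case we set
\[
u=2\one_E-1,\qquad U=\cos\big(\tfrac h2\sqrt{-\Delta}\big)u,\qquad \xi=G*U .
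\]
For $p\in\Gamma$, let $\Theta(p)$ be the set of $\alpha\in(0,\pi)$ such that the line through $p$ making the angle $\alpha$ with $\Gamma$ has a second crossing with $\Gamma$ within distance $0.95h$ of $p$. A multiple point counts as a second crossing. We define
\[
\omega(p)=\int_{\Theta(p)}\sin\alpha\dd\alpha .
\]

The kernel and the identity in the next lemma are due to Reggiani \cite{Reg}. We adapt them to curves with multiplicity.

\begin{lemma}\label{lem:split}
If $\Gamma$ bounds $E$, then
\begin{equation}\label{eq:split}
\gamma\langle u,G*u\rangle=\frac{\gamma}{\mu^2}\tanh^2\Big(\frac{\mu h}2\Big)|T|-\sigma_h|\Gamma|+\Gcal+\Scal,
\end{equation}
where, for some $c_1>0$,
\[
\Gcal\ge c_1\int_\Gamma\omega,\qquad \Scal=\frac{2\gamma}{1+\cosh\mu h}\int\big(|\nabla\xi|^2+\mu^2\xi^2\big).
\]
Both $\Gcal$ and $\Scal$ vanish for stripes of width and distance $h$. The identity, with $\Gcal\ge0$, holds for all $\mu,h>0$.
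\end{lemma}

\begin{proof}
Define
\[
k_1(t)=\frac{\sinh(\mu(h-|t|)_+)}{2\mu(1+\cosh\mu h)},\qquad
k(v)=-\frac{\one_{\{|v|<h\}}}\pi\int_{|v|}^h\frac{k_1'(t)\dd t}{\sqrt{t^2-|v|^2}}\ge0\quad(v\in\R^2).
\]
By Abel's inversion formula, every one-dimensional marginal of $k$ is $k_1$. Direct integration of $k_1$ gives, for every unit vector $\nu$,
\[
\int k=\frac{\tanh^2(\mu h/2)}{\mu^2},\qquad \int|v\cdot\nu|k(v)\dd v=\frac{F(\mu h)}{\mu^3},\qquad
(\widehat G-\widehat k)(\zeta)=\frac{2\cos^2(h|\zeta|/2)}{(1+\cosh\mu h)(\mu^2+|\zeta|^2)}.
\]
Hence $\gamma\langle u,(G-k)*u\rangle=\Scal$.

Let $\iota(x,v)$ be the number of crossings of $[x,x+v]$ with $\Gamma$. Then
\[
u(x)u(x+v)=1-2\iota+4\lfloor\iota/2\rfloor,\qquad \int_T\iota\dd x=\int_\Gamma|v\cdot\nu|,
\]
where $\nu$ is the normal to $\Gamma$. This gives \eqref{eq:split} with $\Gcal=4\gamma\iint k(v)\lfloor\iota/2\rfloor\dd x\dd v$.

For $\iota\ge2$ we have $\lfloor\iota/2\rfloor\ge\iota/3$. Parametrize a segment with a marked crossing $p$ by $x=p-tv$, $t\in[0,1]$; the Jacobian is $|v\cdot\nu|$. If the direction of $v$ belongs to $\Theta(p)$ and $|v|\ge0.97h$, then $\iota\ge2$ for a set of $t$ of measure at least $0.02$. Since $k\ge c$ for $0.97h\le|v|\le0.99h$ and $\gamma h^3\ge c$, the bound on $\Gcal$ follows.

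For stripes of width and distance $h$, we have $\iota\le1$ when $|v|<h$, and $U=0$.
\end{proof}

\begin{lemma}\label{lem:crofton}
\begin{enumerate}[(i)]
\item Let $P$ be a path of length $\ell\le h/2$ made of pieces of $\Gamma$, each used at most with its multiplicity. If its endpoints are at distance $\ell'$, then $\int_P\omega\ge2(\ell-\ell')$.
\item For every ball $B$ of radius $h$, $|\Gamma\cap B|\lesssim h+\int_{\Gamma\cap B}\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Crofton's formula, the integral over all lines of the number of crossings with $P$ is $2\ell$. A line which crosses $P$ exactly once also crosses its chord, so such lines have measure at most $2\ell'$. All the other crossings are counted by $\int_P\omega$. This proves (i).

On any line, at most three crossings in $B$ have no second crossing within $0.95h$. The lines meeting $B$ have measure $2\pi h$, and (ii) follows.
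\end{proof}

\subsection{The boundary of a configuration}
Join by an edge the particles at distance $1$. These edges do not cross, and two edges at the same particle form an angle of at least $\pi/3$. Orient each edge in both ways. Following the boundary of each face, with the face on the right, partitions the oriented edges into \emph{walks}.

Let $Q$ be a large integer, to be fixed in Lemma \ref{lem:contacts}, and let $R=32Q^3$. A walk is \emph{short} if it is closed in the plane and has at most $R$ edges. Otherwise it is \emph{long}. A short walk is \emph{triangular} if it bounds a triangular face. A \emph{corner} is a visit of a long walk to a particle at which the walk changes direction. A particle is \emph{exceptional} if it is isolated, or lies on a short non-triangular walk, or carries a corner. Let $M$ be the number of exceptional particles.

We push each long walk into its face, moving each of its points along the normal by
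\[
\frac b2\min\Big\{1,\frac{(\ell-R)_+}{R}\Big\},
\]
where $\ell$ is the distance along the walk from the nearest corner. From now on, $\Gamma$ is the family of the resulting curves. They coincide with the walks within arclength $R$ of a corner. Each corner increases the length by at most $1/R$, and the length of $\Gamma$ in a unit ball is bounded.

Let $E_0$ be the set of points around which the total winding number of the short walks is odd. Every edge is traversed twice, so the long walks bound $E_0$. Adding to $\one_{E_0}$, modulo $2$, the indicator functions of the regions swept by the push, we obtain a set $E$ bounded by $\Gamma$.

\begin{lemma}\label{lem:contacts}
Let $N_c$ be the number of contacts. If $Q$ is large enough, depending only on $I$, then
\begin{equation}\label{eq:contacts}
3N-N_c\ge|\Gamma|+cM-\frac{c_1}2\int_\Gamma\omega .
\end{equation}
\end{lemma}

\begin{proof}
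Let $n_0$ be the number of isolated particles, $n_1$ the total number of edges of the short non-triangular walks, $n_2$ the number of corners, and $n_3$ the number of long walks closed in the plane. Put $\Omega=\int_\Gamma\omega$.

\emph{Step 1.} Remove the isolated particles and apply Euler's formula on $T$. The Euler characteristic of a face is $1$ if it is a disk, and is nonpositive otherwise. Hence
\[
3N-N_c\ge3n_0+2N_c-3\,\#\{\text{faces which are disks}\}.
\]
The sum of the lengths of all the walks is $2N_c$. A disk has one walk, which is closed in the plane and has length $\ell\ge3$. If the disk is not a triangle, then $\ell-3\ge\ell/4$. Therefore
\begin{equation}\label{eq:euler}
3N-N_c\ge3n_0+\frac{n_1}4+|\Gamma|-\frac{n_2}R-3n_3 .
\end{equation}

\emph{Step 2.} We claim that $n_2\le C_0(n_1+\Omega)$, with $C_0$ absolute. If a walk turns by at least $\pi/3$ at a corner, Lemma \ref{lem:crofton}(i) shows that its two edges there contribute at least $2(2-\sqrt3)$ to $\Omega$.

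Otherwise the angle of the face at this corner lies in $(\frac{2\pi}3,\frac{4\pi}3)\setminus\{\pi\}$. It is not a multiple of $\pi/3$, so the particle has a second non-triangular angle. If this belongs to a short walk, we charge the corner to $n_1$.

Suppose that it belongs to a long walk. It cannot equal $\pi$, because the remaining angles would then have a nonzero sum smaller than $\pi/3$. So it is a corner too. Thus four oriented edges at this particle are part of $\Gamma$, and two of them form an angle of at most $\pi/2$. Lemma \ref{lem:crofton}(i) again gives a fixed contribution to $\Omega$. A particle carries at most six corners, and the claim follows.

\emph{Step 3.} We claim that a closed long walk either has at least $Q$ corners, or contributes at least $Q$ to $\Omega$. Suppose that neither holds. Let $\tau$ be its unit tangent and $\ell=R/2=16Q^3$.

An arc of length $2\ell$ is either straight, or contains a corner and is then part of $\Gamma$. By Lemma \ref{lem:crofton}(i), its chord has length at least $2\ell-Q/2$. If $e$ is the direction of the chord, it follows that $\int|\tau-e|^2\le Q$ on the arc.

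Consider $\bar\tau(s)=\ell^{-1}\int_s^{s+\ell}\tau$. By the last estimate, $|\bar\tau|\ge1-\sqrt{Q/\ell}\ge3/4$, and $\bar\tau$ oscillates by at most $2\sqrt{Q/\ell}$ on any interval of length $\ell$. It is locally constant outside fewer than $Q$ such intervals, so its total oscillation is at most $2Q\sqrt{Q/\ell}=1/2$. But $\bar\tau$ has mean zero, since the walk is closed. This is a contradiction.

Thus $n_3\le(n_2+\Omega)/Q$. Insert Steps 2 and 3 in \eqref{eq:euler}, take $Q$ large, and use $M\le n_0+n_1+n_2$.
\end{proof}

\subsection{A measure of the defects}
We collect the costs in the periodic measure
\[
\mm=\sum_{x\text{ exceptional}}\delta_x+\omega\,\mathcal H^1\llcorner\Gamma+h^{-3}\big(|\nabla\xi|^2+\mu^2\xi^2\big)\dd x,\qquad \Dcal=\mm(T).
\]
Let $R_1=20R$. A point $p\in\R^2$ is \emph{regular} if $B(p,R_1)$ contains no exceptional particle and is traversed at most once by long walks. Otherwise it is \emph{irregular}.

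\begin{lemma}\label{lem:regular}
\begin{enumerate}[(i)]
\item If $p$ is regular, then in $B(p,R_1/4)$ the pair $(X,E)$ is isometric to one of the models
\[
(\emptyset,\emptyset),\qquad(\TT,\R^2),\qquad(\TT_-,\{z<b/2\}),
\]
and $\Gamma=\partial E$ there.
\item If $p$ is irregular, then $\mm(B(p,3R_1))\ge c$.
\end{enumerate}
In particular, a neighbourhood of fixed radius of the irregular set has area $O(\Dcal)$. It contains $O(\Dcal)$ particles and a length $O(\Dcal)$ of $\Gamma$.
\end{lemma}

\begin{proof}
(i) In $B(p,R_1)$ the long walk, if present, is straight. A particle which is not on it is surrounded by six triangles. A particle on it has three triangles on the left and no neighbour on the right.

Starting from a particle in $B(p,R_1/2)$ and moving along edges, one generates a triangular lattice until the walk is met. This cannot happen from the right. So near $p$ there are no particles, or $X$ contains a lattice, or it contains the half lattice on the left of the walk and nothing on the right. The hard core leaves no room for further particles inside a lattice. All short walks near $p$ are triangular and the push equals $b/2$, which identifies $E$.

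(ii) We may assume that $B(p,3R_1)$ contains no exceptional particle. Then $\Gamma$ contains two chords of $B(p,2R_1)$, possibly coincident, which both meet $B(p,R_1+1)$. The measure of the lines meeting both is a positive continuous function on the compact set of such pairs. Hence $\int\omega\ge c$ in this ball.

The last assertion follows from (ii) and Fubini's theorem.
\end{proof}

\section{The one-dimensional problem}\label{sec:1D}

In this section the constants are uniform for $0<\mu\le11$. We set $\kappa_l=\sqrt{4\pi^2l^2+\mu^2}$ and $\kappa=\kappa_1$.

\subsection{Rows and slabs}
We smear the charges, following Onsager \cite{Ons}. Let $q$ be a multiple of a fixed smooth radial function which is positive on $B(0,1/4)$ and vanishes elsewhere. Normalize it by $\int q(x)I_0(\mu|x|)\dd x=1$. Then $\int qv=v(0)$ whenever $\Lcal v=0$ near the support of $q$. For a configuration $X$ let $\rho_X=\sum_{x\in X}q(\cdot-x)$.

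The choice of $a$ in \eqref{eq:par} gives $a\int_{-b/2}^{b/2}e^{\pm\mu z}\dd z=1=\int qe^{\pm\mu z}$. Consider
\[
w_0=G*\big(\rho_{\Z\times\{0\}}-a\one_{\{|z|<b/2\}}\big).
\]
By Poisson summation,
\begin{equation}\label{eq:w0}
w_0(s,z)=\sum_{l\ne0}\frac{e^{-\kappa_l|z|}}{2\kappa_l}\cos(2\pi ls)\qquad\text{for }|z|\ge b/2 .
\end{equation}
The term $l=0$ has cancelled. The mean of $w_0$ in $s$ solves $-v''+\mu^2v=O(1)$ and vanishes for $|z|\ge b/2$, so it is bounded in $W^{2,\infty}$ uniformly in $\mu$. The other modes come from the smooth function $q$. Hence $w_0$ and its first two derivatives are bounded by $Ce^{-\kappa|z|}$.

Summing over rows, we define
\[
w_\infty=\sum_{i\in\Z}w_0(s-i/2,z-ib),\qquad w_-=\sum_{i\le0}w_0(s-i/2,z-ib).
\]
They satisfy
\begin{equation}\label{eq:models}
\Lcal w_\infty=\rho_\TT-a,\qquad \Lcal w_-=\rho_{\TT_-}-a\one_{\{z<b/2\}}.
\end{equation}
By uniqueness of bounded solutions, $w_\infty$ has all the symmetries of $\TT$.

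Fix a smooth $\chi$ supported in $B(0,1)$, invariant under the point group of $\TT$, with $\sum_{y\in\TT}\chi(\cdot-y)=1$. Fix also a smooth even function $\varphi(s)$ supported in $(-1,1)$, with $\sum_{j\in\Z}\varphi(s-j)=1$. The boundary layer is
\[
w_\partial=w_--w_\infty\sum_{y\in\TT_-}\chi(\cdot-y).
\]
It is even and $1$-periodic in $s$. Together with its first two derivatives, it is bounded by $Ce^{-\kappa|z|}$. For $|z|\ge1$ it solves $\Lcal w_\partial=0$ and has mean zero in $s$.

\subsection{The interaction with a distant strip}
Consider a perfect strip $P$ of $n$ rows, with slab $\Sigma$. Suppose that its row closest to the origin meets the $z$-axis at height $z$, with $|z|\ge10$, and forms an angle $\vartheta$ with the $s$-axis, with $|\vartheta|\le1/10$. Let $\sigma\in\R/\Z$ be the position of the particles of this row, measured along the row from the $z$-axis. We set
\[
\Phi(z,\vartheta,\sigma)=\int_{\R^2}\varphi\,w_\partial\,(\rho_P+a\one_\Sigma).
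\]

\begin{lemma}\label{lem:Phi}
Let $|z^*|$ be large, $\sigma^*\in\{0,\frac12\}$ and $|z-z^*|\le1$. Put $\beta=e^{-\kappa|z^*|}$ and $d=\dist(\sigma-\sigma^*,\Z)$. Then
\[
\Phi(z,\vartheta,\sigma)-\Phi(z^*,0,\sigma^*)=a^*(z-z^*)+\mathcal R,
\]
where $a^*=\partial_z\Phi(z^*,0,\sigma^*)=O(\beta)$ and
\begin{equation}\label{eq:R1}
|\mathcal R|\le C\beta\big((z-z^*)^2+\vartheta^2+d^2\big).
\end{equation}
If moreover $z^*>0$ and $\sigma^*=\frac12$, then
\begin{equation}\label{eq:R2}
\mathcal R\ge c\beta d^2-C\beta\big((z-z^*)^2+\vartheta^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Moving the strip amounts to moving the function $\varphi w_\partial$. So $\Phi$ and its first two derivatives are $O(\beta)$. The reflection $s\mapsto-s$ gives $\Phi(z,-\vartheta,-\sigma)=\Phi(z,\vartheta,\sigma)$. Hence $\partial_\vartheta\Phi=\partial_\sigma\Phi=0$ at $(z^*,0,\sigma^*)$, and \eqref{eq:R1} is Taylor's formula.

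Let $z^*>0$ and $\vartheta=0$. The slab does not contribute, because $w_\partial$ has mean zero in $s$. By the mean value property, each row contributes the value of $w_\partial=w_-$ at one of its particles. From \eqref{eq:w0} we obtain
\[
\Phi(z^*,0,\sigma)=\sum_{l\ge1}\frac{e^{-\kappa_lz^*}}{\kappa_l}\,\frac{1-\theta_l^{\,n}}{(1-\theta_l)^2}\cos(2\pi l\sigma),\qquad\theta_l=(-1)^le^{-\kappa_lb}.
\]
The first coefficient is at least $c\beta$. The sum of the remaining terms is $o(\beta)$ in $C^2$ as $z^*\to\infty$, and is even about $\sigma=\frac12$. Therefore
\[
\Phi(z^*,0,\sigma)-\Phi(z^*,0,\tfrac12)\ge c\beta d^2.
\]
Now expand $\Phi$ in $(z,\vartheta)$ at $(z^*,0,\sigma)$. The mixed terms are $O(\beta d(|z-z^*|+|\vartheta|))$, and Young's inequality gives \eqref{eq:R2}.
\end{proof}

\section{From particles to sets}\label{sec:sets}

Let $X$ be half filled and $\rho=\rho_X$. Let $X_1$ be the set of particles which are regular points, and $X_2\subset X_1$ the set of those which lie on a long walk. For $x\in X_1$, a superscript $x$ means that a function is written in the coordinates of the model of Lemma \ref{lem:regular}, with $x$ as the origin. Define
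\[
Y(x)=\int_{\R^2}(\varphi w_\partial)^x(\rho+a\one_E)+Y_0,\qquad x\in X_2,
\]
where $Y_0=O(1)$ is a constant fixed in the next proof. Notice that $|Y|\le C$.

\begin{lemma}\label{lem:sets}
We have
\begin{equation}\label{eq:count}
|E|=\frac{|T|}2+O(\Dcal),\qquad \#X_2=|\Gamma|+O(\Dcal).
\end{equation}
Moreover, for a constant $C_\mu$ independent of $X$,
\begin{equation}\label{eq:sets}
\frac12\sum_{x\ne y}G(x-y)\ge C_\mu|T|+\frac{a^2}8\langle u,G*u\rangle+\frac12\sum_{x\in X_2}Y(x)-C\mu^{-2}\Dcal .
\end{equation}
If all points are regular, these relations are equalities without the error terms.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:regular}, $\#X_1=N+O(\Dcal)$ and $\#X_2=|\Gamma|+O(\Dcal)$.

The function $v=\one_{\{z<b/2\}}-\sum_{y\in\TT_-}\chi(\cdot-y)$ is supported in $|z|\le1$ and is $1$-periodic in $s$. It is odd under the reflection through the point $(\frac14,\frac b2)$, so $\int\varphi v=0$. The function
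\[
\one_E-\sum_{X_1}\chi^x-\sum_{X_2}(\varphi v)^x
\]
is bounded, and vanishes at distance more than $10$ from the irregular set. Since $\int\chi=b$, this proves \eqref{eq:count}.

Next we set
\[
w=\sum_{x\in X_1}(\chi w_\infty)^x+\sum_{x\in X_2}(\varphi w_\partial)^x,\qquad f=\rho-a\one_E-\Lcal w .
\]
By the exponential decay of $w_\partial$, we have $|w|\le C$. We claim that $\|f\|_{L^1}\lesssim\Dcal$. Write
\[
\Lcal(\varphi w_\partial)=\varphi\Lcal w_\partial-\psi,\qquad\psi=2\varphi'\partial_sw_\partial+\varphi''w_\partial .
\]
The functions $\varphi\Lcal w_\partial$ and $\Lcal(\chi w_\infty)$ are supported in $B(0,2)$. By \eqref{eq:models}, the bounded function $f-\sum_{X_2}\psi^x$ therefore vanishes at distance more than $10$ from the irregular set.

Along a maximal run of consecutive particles of $X_2$ on a line, the sum of the $\varphi^x$ is constant in $s$ except near the ends. So the sum of the $\psi^x$ has $L^1$ norm $O(1)$ for each end. Each end is adjacent to an irregular particle, and the claim follows.

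By the mean value property, $\sum_{x\ne y}G(x-y)=\langle\rho,G*\rho\rangle-N\int q\,(G*q)$. Since $\rho=(a\one_E+f)+\Lcal w$,
\begin{align*}
\langle\rho,G*\rho\rangle&=\langle a\one_E+f,G*(a\one_E+f)\rangle+\langle w,\rho+a\one_E+f\rangle\\
&\ge a^2\langle\one_E,G*\one_E\rangle+\langle w,\rho+a\one_E\rangle-C\mu^{-2}\|f\|_{L^1}.
\end{align*}
Here we used $\langle f,G*f\rangle\ge0$ and $0\le G*\one_E\le\mu^{-2}$.

The integral $\int(\chi w_\infty)^x(\rho+a\one_E)$ takes one bounded value on $X_1\setminus X_2$ and another on $X_2$. Let $Y_0$ be the second value minus the first. Then $\langle w,\rho+a\one_E\rangle$ equals $\sum_{X_2}Y$ plus a bounded constant times $\#X_1$. Finally,
\[
4\langle\one_E,G*\one_E\rangle=\langle u,G*u\rangle+\mu^{-2}(4|E|-|T|).
\]
Together with \eqref{eq:count} and $N=|T|/(2b)$, this gives \eqref{eq:sets}. If all points are regular, then $f=0$ and $X_1=X$.
\end{proof}

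\begin{proposition}\label{prop:lower}
There is a constant $e_h$, independent of $X$, such that
\begin{equation}\label{eq:lower}
\Ecal(X)\ge e_h|T|+(1-\sigma_h)|\Gamma|+\frac\eps2\sum_{x\in X_2}Y(x)+c\Dcal .
\end{equation}
If all points are regular, then equality holds with $\Gcal+\Scal$ in place of $c\Dcal$.
\end{proposition}

\begin{proof}
We have $\Ecal=-3N+(3N-N_c)+\frac\eps2\sum G$. Apply \eqref{eq:contacts}, \eqref{eq:sets} and \eqref{eq:split}. The terms $cM+\frac{c_1}2\int_\Gamma\omega+\Scal$ are at least $c\Dcal$. They absorb the error $C\eps\mu^{-2}\Dcal=O(\Dcal/h)$. If all points are regular, then $3N-N_c=\#X_2=|\Gamma|$.
\end{proof}

\section{A local rigidity estimate}\label{sec:rig}

Let $K=1000$ and $D(p)=\mm(B(p,Kh))$. Let $c_*>0$ be smaller than the constant in Lemma \ref{lem:regular}(ii). We call $p$ \emph{good} if $D(p)\le c_*$.

\begin{proposition}[Local rigidity]\label{prop:rig}
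Let $p$ be good.
\begin{enumerate}[(i)]
\item All points of $B(p,(K-1)h)$ are regular, and in this ball $\Gamma$ is a union of disjoint chords. In $B(p,10h)$ their mutual distances are at least $0.9h$. At least one of them meets $B(p,h)$.
\item Suppose that $p\in\Gamma$. The normal line at $p$ meets the next chord on the side of $E$ at a distance $t(p)\in b\N$, and this chord is parallel to the one through $p$. On the other side it meets the next chord at a distance $g(p)$, and this chord forms an angle $\vartheta(p)$ with the one through $p$. Moreover,
\begin{equation}\label{eq:rig}
(t-h)^2+(g-h)^2+h^2\vartheta^2\le Ch\,D(p).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Regularity follows from Lemma \ref{lem:regular}(ii). Thus $\Gamma$ is locally a single straight line, and consists of disjoint chords.

Suppose that two chords come closer than $0.9h$ in $B(p,10h)$. On a piece of length $h/100$ of the first one, the second is at distance less than $0.91h$. There $\omega\ge c$, so $D(p)\ge ch$, which is false for large $h$.

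Let $\psi$ be a fixed test function rescaled to size $h$, with support in $B(p,Kh)$. Since $\Lcal\xi=U$,
\begin{equation}\label{eq:test}
\Big|\int U\psi\Big|=\Big|\int\nabla\xi\cdot\nabla\psi+\mu^2\xi\psi\Big|\lesssim\big(h^3D(p)\big)^{1/2}.
\end{equation}
The function $U$ is the solution at time $h/2$ of the wave equation with initial data $(u,0)$. So $U(x)$ depends only on $u$ in $B(x,h/2)$. If $\Gamma$ missed $B(p,h)$, then $U$ would be constantly $1$ or $-1$ in $B(p,h/2)$. Then \eqref{eq:test} would give $h^2\lesssim h^{3/2}$. This proves (i).

For (ii), take coordinates in which $p=0$ and its chord is $\{z=0\}$, with either side as the upper one. The chords meeting $B(0,2h)$ are disjoint in $B(0,(K-1)h)$, so their slopes are at most $1/200$. In $B(0,2h)$, $u$ is a constant plus a sum of step functions with alternating jumps $\pm2$. Under the wave equation, each step splits into two half steps, moved by $h/2$ along its normal.

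Consider the rectangle $|s|<h/10$, $0<z<h$. By (i), $U$ has at most two jumps there. One has size $1$ and lies on $z=h/2$. The other is opposite, and comes from the first chord above. If this chord meets the $z$-axis at height $g$ and has angle $\vartheta$, the jump lies on $z=h/2+v(s)$, where
\[
v(s)=g+s\tan\vartheta-\frac h2-\frac h{2\cos\vartheta}\ge-0.11h .
\]
We put $v=+\infty$ if no chord above meets $B(0,2h)$.

Take $\psi=\psi_1(s/h)\psi_2(z/h)$, where $\psi_1\in C_c^\infty(-\frac1{10},\frac1{10})$ and $\psi_2\in C_c^\infty(0,1)$. We require $\int\psi_2=0$, $\psi_2=1$ on $[0.35,0.65]$, and $\psi_2\ge0$ on $[0.35,1]$. Then
\[
\int U\psi=\pm h\int\psi_1(s/h)\int_{1/2}^{1/2+v(s)/h}\psi_2(\tau)\dd\tau\dd s .
\]
If $v(0)\ge h/10$, a nonnegative $\psi_1$ gives $|\int U\psi|\ge ch^2$, which contradicts \eqref{eq:test}. Hence the chord exists, and the inner integral equals $v(s)/h$. Taking $\psi_1$ first even and then odd, we get
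\[
v(0)^2+h^2\tan^2\vartheta\lesssim hD(p).
\]
Since $g-h=v(0)+O(h\vartheta^2)$, this proves \eqref{eq:rig} on both sides.

On the side of $E$, the region between the two chords is filled by one lattice, and both chords run along its rows. Their angle is small and is a multiple of $\pi/3$. So they are parallel, and $t\in b\N$.
\end{proof}

Let $\Gamma_0$ be the set of good points of $\Gamma$, and let $Z=\{x:\ \mm(B(x,2Kh))>c_*\}$. Clearly $\Gamma\setminus\Gamma_0\subset Z$.

\begin{lemma}\label{lem:area}
We have $|\Gamma\cap Z|\lesssim h\Dcal$. If $h\in b\N$, then
\begin{equation}\label{eq:area}
|\Gamma|=\frac{|T|}h+O(h\Dcal),\qquad \int_{\Gamma_0}(g-h)=O(h^2\Dcal).
\end{equation}
\end{lemma}

\begin{proof}
By Fubini's theorem and Markov's inequality, the $h$-neighbourhood of $Z$ has area $O(h^2\Dcal)$. Integrating Lemma \ref{lem:crofton}(ii) over the centres in this neighbourhood gives $|\Gamma\cap Z|\lesssim h\Dcal$.

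By Proposition \ref{prop:rig}(i), the length of $\Gamma_0$ in any ball of radius $Kh$ is $O(h)$. Hence $\int_{\Gamma_0}D\lesssim h\Dcal$.

From each $p\in\Gamma_0$, draw the normal segment on each side up to the bisector between its chord and the next one. The two lengths are $t/2$ and $g/2+O(h\vartheta^2)$. The interior points of these segments have $p$ as their unique nearest point on $\Gamma$, so the segments do not overlap. By Proposition \ref{prop:rig}(i), they cover almost all of the complement of $Z$. Therefore
\[
2|E|=\int_{\Gamma_0}t+O(h^2\Dcal),\qquad 2|T\setminus E|=\int_{\Gamma_0}g+O(h^2\Dcal).
\]
If $h\in b\N$, then $t-h\in b\Z$, and so $|t-h|\le(t-h)^2/b\lesssim hD$. Thus $\int_{\Gamma_0}|t-h|\lesssim h^2\Dcal$. Both claims now follow from \eqref{eq:count}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section $h=nb$. For $S_n$ all points are regular, and $Y$ takes the same value $Y^*$ at every particle of $X_2$. We have to compare $\sum Y$ with $Y^*\#X_2$, without any error proportional to the volume.

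For $x\in X_2$ we use the coordinates $(s,z)$ of its model. Let $I_x\subset\Gamma$ be the unit segment centred at $(0,b/2)$. For $J\ge1$ set
\[
D_J(x)=\mm(B(x,2KJh)).
\]
We call $x$ \emph{$J$-clean} if $D_J(x)\le(Jh)^{-9}$. A $J$-clean particle is $J'$-clean for all $J'\le J$. We denote by $\Pi_J$ any quantity of the form $(Jh)^C$. Since the density of particles is bounded,
\begin{equation}\label{eq:markov}
\sum_{x\in X_2}D_J(x)\le\Pi_J\Dcal,\qquad \#\{x\in X_2\text{ not $J$-clean}\}\le\Pi_J\Dcal .
\end{equation}

Let $x$ be $J$-clean. Proposition \ref{prop:rig} applies at every point of $\Gamma\cap B(x,6Jh)$. It gives $t=h$ and $|g-h|+h|\vartheta|\lesssim(hD_J(x))^{1/2}$. So the $z$-axis crosses a sequence of perfect strips of $n$ rows. We number them $j=-J,\dots,J$, with $x$ in strip $0$.

For $j\ne0$, let $(z_j,\vartheta_j,\sigma_j)$ be the parameters of strip $j$, as in Lemma \ref{lem:Phi}. For $S_n$ they are $(z_j^*,0,\sigma_j^*)$, where $\sigma_j^*\in\{0,\frac12\}$, $\sigma_1^*=\frac12$ and
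\[
z_j^*=(2j-1)h+b\quad(j>0),\qquad z_j^*=2jh\quad(j<0).
\]
Adding the deviations of the gaps, we find $|z_j-z_j^*|\le1$, $|\vartheta_j|\le1/10$ and
\begin{equation}\label{eq:dev}
(z_j-z_j^*)^2+\vartheta_j^2\le\Pi_JD_J(x).
\end{equation}
Let $\beta_j=e^{-\kappa|z_j^*|}$. Then $\beta_j\lesssim\beta_1e^{-\kappa|j|h}$ for $j\ne1$.

Finally, we measure the failure of staggering by
\[
d(x)=\dist(\sigma_1-\tfrac12,\Z)\quad\text{if $x$ is $1$-clean},\qquad d(x)=1\quad\text{otherwise}.
\]

\begin{lemma}[Stability]\label{lem:stab}
We have
\[
\sum_{x\in X_2}\big(Y(x)-Y^*\big)\ge c\beta_1\sum_{x\in X_2}d(x)^2-Ch\Dcal .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: truncation.} If the centre of $I_x$ is not good, then $I_x\subset Z$. By Lemma \ref{lem:area} there are $O(h\Dcal)$ such particles, and for them we use $|Y-Y^*|\le C$.

If the centre of $I_x$ is good, then $X$ and $E$ coincide with the half lattice model in $B(x,0.8h)$. Hence $|Y(x)-Y^*|\lesssim e^{-h}$. We use this for the remaining particles which are not $1$-clean.

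If $x$ is $J$-clean, strip $0$ gives the same contribution as in $S_n$. So
\[
Y(x)-Y^*=\sum_{0<|j|\le J}\Delta_j(x)+O(e^{-Jh}),\qquad\Delta_j=\Phi(z_j,\vartheta_j,\sigma_j)-\Phi(z_j^*,0,\sigma_j^*).
\]
We use this with the largest admissible $J$, or let $J\to\infty$ if there is none. By \eqref{eq:markov},
\begin{equation}\label{eq:trunc}
\sum_x(Y(x)-Y^*)=\sum_{j\ne0}\ \sum_{x\ |j|\text{-clean}}\Delta_j(x)+O(h\Dcal).
\end{equation}
We expand each $\Delta_j$ by Lemma \ref{lem:Phi}. Fix $j$, let $J=|j|$, and let $x$ range over the $J$-clean particles. Going from $x$ to strip $j$, the $z$-axis enters $J$ gaps, at points $p_1,\dots,p_J\in\Gamma_0$.

\emph{Step 2: second order terms.} By \eqref{eq:dev} and \eqref{eq:markov}, the sum over $x$ of $(z_j-z_j^*)^2+\vartheta_j^2$ is at most $\Pi_J\Dcal$.

Let $d_j=\dist(\sigma_j-\sigma_j^*,\Z)$, and let $x_i\in X_2$ be a particle closest to $p_i$. For parallel strips, $\sigma_j-\sigma_j^*$ is a signed sum of the failures of staggering across the $J$ gaps. Tilts change each term by at most $\Pi_JD_J(x)^{1/2}$. Thus
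\[
d_j(x)\le\sum_{i=1}^Jd(x_i)+\Pi_JD_J(x)^{1/2}.
\]
This is trivially true if some $x_i$ is not $1$-clean. Each particle occurs as an $x_i$ at most $\Pi_J$ times. Therefore
\begin{equation}\label{eq:dj}
\sum_xd_j(x)^2\le\Pi_J\Big(\sum_{y\in X_2}d(y)^2+\Dcal\Big).
\end{equation}

\emph{Step 3: first order terms.} We claim that
\begin{equation}\label{eq:first}
\Big|\sum_x(z_j-z_j^*)\Big|\le\Pi_J\Dcal .
\end{equation}
Tilts affect the lengths cut on the $z$-axis only to second order. Hence
\[
z_j-z_j^*=\operatorname{sign}(j)\sum_{i=1}^J\big(g(p_i)-h\big)+O(\Pi_JD_J(x)).
\]
Fix $i$. Project $I_x$ in the $z$-direction onto the chord through $p_i$. The image is a segment $I_x'\subset\Gamma_0$ centred at $p_i$, of length $1+O(\Pi_JD_J(x))$. Since $g$ is affine on it,
\[
g(p_i)-h=\int_{I_x'}(g-h)+O(\Pi_JD_J(x)).
\]

From a point of $I'_x$ one recovers the chord of $I_x$ by counting chords on the side of $E$. One counts $2i-2$ chords if $j>0$, and $2i-1$ if $j<0$. So the segments $I'_x$ have disjoint interiors. The same counting shows that they cover every $p\in\Gamma$ with $\mm(B(p,3KJh))\le(Jh)^{-9}$. The rest of $\Gamma$ has length at most $\Pi_J\Dcal$, and $|g-h|\le h$ on $\Gamma_0$. Consequently
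\[
\sum_x\big(g(p_i)-h\big)=\int_{\Gamma_0}(g-h)+O(\Pi_J\Dcal),
\]
and \eqref{eq:first} follows from \eqref{eq:area}.

\emph{Step 4.} In \eqref{eq:trunc}, use \eqref{eq:R2} for $j=1$ and \eqref{eq:R1} for $j\ne1$. By \eqref{eq:markov}, \eqref{eq:dj} and \eqref{eq:first}, the double sum is at least
\[
\Big(c\beta_1-\sum_{j\ne0,1}\beta_j\Pi_{|j|}\Big)\sum_{x\in X_2}d(x)^2-\sum_{j\ne0}\beta_j\Pi_{|j|}\,\Dcal .
\]
As $h\to\infty$, the first series is $o(\beta_1)$ and the second tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha=1-\sigma_h+\eps Y^*/2$. By \eqref{eq:par} and \eqref{eq:window},
\[
|\alpha|\lesssim|\mu h-y_A|+\mu^2\lesssim\frac{\eta+\mu}h .
\]
For $S_n$ we have $\Gcal=\Scal=0$ and $\#X_2=|\Gamma|=|T|/h$. The equality case of Proposition \ref{prop:lower} gives $e(S_n)=e_h+\alpha/h$.

For a general $X$, Proposition \ref{prop:lower}, Lemma \ref{lem:stab} and \eqref{eq:count} give
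\[
\Ecal(X)-e(S_n)|T|\ge\alpha\Big(|\Gamma|-\frac{|T|}h\Big)+(c-C\eps h)\Dcal+c\eps\beta_1\sum_{X_2}d^2 .
\]
By \eqref{eq:area}, the first term on the right is $O((\eta+\mu)\Dcal)$. Choosing $\eta$ and $\mu_0$ small, we obtain
\begin{equation}\label{eq:final}
\Ecal(X)-e(S_n)|T|\ge c\Dcal+c\eps\beta_1\sum_{x\in X_2}d(x)^2 .
\end{equation}

If $e(X)=e(S_n)$, then $\Dcal=0$ and $d=0$. By Proposition \ref{prop:rig}, $X$ is a union of parallel perfect strips with $t=g=h$. Since $d=0$, facing rows are staggered by $1/2$. Hence $X$ is isometric to $S_n$.
\end{proof}

\section{Other boundary conditions, couplings and kernels}\label{sec:other}

\begin{proof}[Proof of Corollary \ref{cor:free}]
Here the constants may depend on all the parameters except $L$. Restrict $S_n$ to $[0,L]^2$, and add or remove $O(L)$ particles. This shows that $X_L$ has energy at most $e(S_n)L^2+O(L)$.

Choose $L'\in[L+100,L+101]$ with $L'^2/(2b)\in\N$. Place $X_L$ in the middle of a square of side $L'$. There is room in the surrounding frame for the $O(L)$ particles needed to reach half filling. The periodic extension has energy at most $e(S_n)L'^2+O(L)$ per period. By \eqref{eq:final}, $\Dcal+\sum d^2=O(L)$.

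Fix a large radius $r'$ and a small $\delta'>0$. Outside a set of centres $p$ of area $O(L)$, both $\mm(B(p,r'))$ and the sum of $d^2$ over $B(p,r')$ are smaller than $\delta'$. For suitable $r'$ and $\delta'$, Proposition \ref{prop:rig} gives the conclusion at these centres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $h$ with $\sigma_h=1$. By \eqref{eq:par}, $h=h_*+O(\mu)$.

Consider first a half filled periodic array of parallel perfect strips. Suppose that its successive slabs and gaps have widths $h+v_i$, with $|v_i|\le1$. Then $U$ is supported on layers of thickness $|v_i|$ in the middle of the slabs and gaps, with masses $(-1)^iv_i$ per unit length, up to a global sign. The one-dimensional Green function is $e^{-\mu|z|}/(2\mu)$. Also $\Gcal=O(h^{-3}|\Gamma|)$, because $k_1(t)\lesssim(h-|t|)_+$. The equality case of Proposition \ref{prop:lower} gives
\begin{equation}\label{eq:parallel}
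\frac{\Ecal-e_h|T|}{|\Gamma|}=\frac{\gamma}{\mu(1+\cosh\mu h)}\operatorname*{mean}_i\sum_{j\in\Z}(-1)^{i+j}v_iv_je^{-\mu h|i-j|}+O(h^{-3}).
\end{equation}
The right-hand side is $O(h^{-2})$. Taking $S_n$ with $n$ closest to $h/b$, we see that the infimum of $e$ is at most $e_h+Ch^{-3}$.

For the configuration $X$ of the statement, Lemma \ref{lem:crofton}(ii) gives $|\Gamma|\lesssim|T|/h+\Dcal$. Since $|Y|\le C$, \eqref{eq:count} and \eqref{eq:lower} yield $\Dcal\lesssim h^{-3}|T|$. By Markov's inequality,
\[
\mm\big(B(p,(2r+K+2)h)\big)\le\frac{c\lambda^2}h
\]
for all $p$ outside a set of density $O(r^2/\lambda^2)$. For $\lambda\le\sqrt{h_*}/C$ the right-hand side is at most $c_*$, and Proposition \ref{prop:rig} concludes the proof.
\end{proof}

\begin{remark}\label{rmk:alt}
Let $h_*/b=n+\frac12$ and $y=\mu h$. For $S_n$ and $S_{n+1}$, the mean in \eqref{eq:parallel} is $\frac{b^2}4\tanh\frac y2+o(1)$. Now alternate strips of $n$ and $n+1$ rows, with gaps $(n+\frac12)b$. Up to $o(1)$, the sequence $v_i$ is $\frac b2,0,-\frac b2,0,\dots$, and the mean is $\frac{b^2}8\tanh y+o(1)$. Since $\tanh y<2\tanh\frac y2$, this array has lower energy than both $S_n$ and $S_{n+1}$ for small $\mu$.
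\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:dlvo}]
Comparing Fourier transforms, we have
\[
\frac{e^{-\mu r}}r=4\int_0^\infty G_m(r)\dd\tau,\qquad m=\sqrt{\mu^2+\tau^2}.
\]
Let $h=nb$. We keep one family $\Gamma$, one set $E$ and one measure $\mm$, the last defined with the mass $\mu$. We apply Lemmas \ref{lem:split}, \ref{lem:sets} and \ref{lem:stab} to each kernel $G_m$, with coupling $4A\mu^2\dd\tau$, and integrate. A subscript $m$ denotes the corresponding quantities.

The remainders $\Gcal_m$ and $\Scal_m$ are nonnegative for all $m$. The range $\tau\le\mu$ has total coupling $4A\mu^3$, and there $\widehat G_m\ge\widehat G_\mu/2$. So this range alone controls $\int_\Gamma\omega$ and the last term of $\mm$, as before. We choose $Q$ accordingly. The coefficient which replaces $\sigma_h$ is
\[
A\mu^2\int_0^\infty\frac{a_m^2F(mh)}{m^3}\dd\tau=\frac{4A}3\int_0^\infty\frac{F(\mu h\sqrt{1+\tau^2})}{(1+\tau^2)^{3/2}}\dd\tau+O(\mu^2|\log\mu|).
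\]

For $m\le11$, the proofs of Lemmas \ref{lem:sets} and \ref{lem:stab} hold with uniform constants, as do the estimates of Section \ref{sec:1D}. The total error is at most
\[
C\mu^2\int_0^{11}(m^{-2}+h)\dd\tau\,\Dcal\lesssim\mu\Dcal .
\]
The terms in $\sum d^2$ are nonnegative, and the range $\tau\le\mu$ contributes at least $c\mu^3e^{-2\pi h}\sum d^2$.

For $m>11$, the normalizations give $a_m+\|q_m\|_{C^3}\lesssim e^{-m/5}$. Hence $w_0$ and its first two derivatives are bounded by $Ce^{-m/6}e^{-10|z|}$. It follows that $Y_m=O(e^{-m/7})$, and that the error in \eqref{eq:sets} is $O(e^{-m/7}\Dcal)$. In the proof of Lemma \ref{lem:stab} we now use \eqref{eq:R1} also for $j=1$, with $\beta_j=e^{-m/7}e^{-10|z_j^*|}$. This gives
\[
\sum_{X_2}(Y_m-Y_m^*)\ge-Ce^{-m/7}\Big(h\Dcal+e^{-9h}\sum_{X_2}d^2\Big).
\]
After integration in $\tau$, both terms are absorbed, since $9>2\pi$.

All the equality cases hold for $S_n$ and every $m$. The coefficient $\alpha$ now satisfies $|\alpha|h\lesssim\eta+\mu|\log\mu|$. We obtain \eqref{eq:final} with $\mu^3e^{-2\pi h}$ in place of $\eps\beta_1$, and we conclude as before.
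\end{proof}

\begin{thebibliography}{99}
\bibitem{CCA} A. de Candia, E. Del Gado, A. Fierro, N. Sator, M. Tarzia, A. Coniglio, Columnar and lamellar phases in attractive colloidal systems, \emph{Phys. Rev. E} 74 (2006).
\bibitem{DR19} S. Daneri, E. Runa, Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension, \emph{Arch. Ration. Mech. Anal.} 231 (2019).
\bibitem{DR20} S. Daneri, E. Runa, Pattern formation for a local/nonlocal interaction functional arising in colloidal systems, \emph{SIAM J. Math. Anal.} 52 (2020); arXiv:1810.11884.
\bibitem{DR21} S. Daneri, E. Runa, Periodic striped configurations in the large volume limit, arXiv:2110.09914.
\bibitem{DR24} S. Daneri, E. Runa, A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions, arXiv:2406.13773.
\bibitem{DF} L. De Luca, G. Friesecke, Crystallization in two dimensions and a discrete Gauss--Bonnet theorem, \emph{J. Nonlinear Sci.} 28 (2018).
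\bibitem{GLL} A. Giuliani, J. L. Lebowitz, E. H. Lieb, Ising models with long-range antiferromagnetic and short-range ferromagnetic interactions, \emph{Phys. Rev. B} 74 (2006).
\bibitem{GS} A. Giuliani, R. Seiringer, Periodic striped ground states in Ising models with competing interactions, \emph{Comm. Math. Phys.} 347 (2016).
\bibitem{GR} M. Goldman, E. Runa, On the optimality of stripes in a variational model with non-local interactions, \emph{Calc. Var. Partial Differential Equations} 58 (2019).
\bibitem{Har} H. Harborth, L\"osung zu Problem 664A, \emph{Elem. Math.} 29 (1974).
\bibitem{HR} R. C. Heitmann, C. Radin, The ground state for sticky disks, \emph{J. Stat. Phys.} 22 (1980).
\bibitem{IR} A. Imperio, L. Reatto, A bidimensional fluid system with competing interactions: spontaneous and induced pattern formation, \emph{J. Phys.: Condens. Matter} 16 (2004).
\bibitem{Ons} L. Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} 43 (1939).
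\bibitem{Reg} D. Reggiani, Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies, arXiv:2610.08485.
\bibitem{Sear} R. P. Sear, S.-W. Chung, G. Markovich, W. M. Gelbart, J. R. Heath, Spontaneous patterning of quantum dots at the air-water interface, \emph{Phys. Rev. E} 59 (1999).
\bibitem{The} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} 262 (2006).
\end{thebibliography}

\end{document}
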